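\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
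\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[translation functors and unitary representations]{Translation functors and unitary representations of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the infinitesimal characters that can occur when a unitary representation of a real reductive group is tensored with a finite-dimensional one. The bound is a real counterpart of the bounds on exponents of unitary representations of $p$-adic groups. It implies that cohomological induction preserves unitarity, whatever the infinitesimal character, as soon as one $K$-type of the inducing module is dominant by an absolute constant. It also strengthens the FPP theorem of Davis and Mason-Brown, and gives an elementary proof of that theorem.
\end{abstract}

\maketitle

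\section{introduction}

This paper rests on one inequality, which holds for every unitary representation of every connected real reductive group $G$. Let $X$ be an irreducible unitary $(\frg,K)$-module, let $E$ be an irreducible finite-dimensional representation with highest weight $\xi$, and let $V$ be a composition factor of $X\otimes E^*$. Assume for now that the infinitesimal characters $\Lam_X$ and $\Lam_V$ are real. To a $K$-type $\sigma$, Vogan's classification attaches a dominant weight $\lam(\sigma)$. When $\sigma$ is a lowest $K$-type, $\lam(\sigma)$ is the discrete part of the Langlands parameter. We prove that for every $K$-type $\sigma$ of $V$,
\begin{equation}
\label{e:intro-main}
|\Lam_X|^2-|\Lam_V|^2\;\le\; 2\ip{\lam(\sigma)}{\xi}+|\xi|^2 .
\end{equation}
The right side does not involve the continuous parameter. So, however long the continuous parameter of a unitary representation may be, translation cannot exploit that length to shorten the infinitesimal character. A sharper form of \eqref{e:intro-main} is Theorem \ref{t:ineq}.

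The first application constructs unitary representations. Let $\frq=\frl\oplus\fru$ be a $\theta$-stable parabolic subalgebra, let $Z$ be an irreducible unitary representation of its Levi subgroup $L$, and let $\caL_S(Z)$ be the cohomologically induced module. Vogan \cite{V2} proved that $\caL_S(Z)$ is unitary in the weakly good range, which is a positivity condition on the whole infinitesimal character of $Z$. He extended this to the much larger weakly fair range under the special hypothesis that $Z$ is weakly unipotent. Theorem \ref{t:main} needs neither hypothesis. It says that $\caL_S(Z)$ is nonzero and unitary whenever $Z$ has a single $L\cap K$-type $\tau$ with
\begin{equation}
\label{e:intro-ind}
\ip{\lam^L(\tau)+\rho(\fru)}{\beta^\vee}\ge 3\qquad\text{for all roots $\beta$ of $\fru$.}
\end{equation}
The constant is the same for all groups. By contrast, the amount of dominance needed to reach the weakly good range grows with the rank (Example \ref{e:sp}).

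The second application excludes unitary representations. Vogan's FPP conjecture, proved by Davis and Mason-Brown \cite{DM} using Hodge theory, concerns a unitary representation with real dominant infinitesimal character $\Lam$ which is not cohomologically induced in the good range. It asserts that $\ip{\Lam}{\alpha^\vee}\le1$ for every simple root $\alpha$. In Theorem \ref{t:fpp} we deduce this from \eqref{e:intro-main}, for linear and nonlinear groups alike, and we exhibit $K$-types on which the form is indefinite when the bound fails. That argument translates only by fundamental weights, inside the dominant chamber. Other weights give new constraints. For instance, let $G$ be split and let $X$ be a unitary Langlands quotient of a minimal principal series with real parameter $\nu$. Theorem \ref{t:split} shows that
\begin{equation}
\label{e:intro-split}
|\nu|\le|\nu-2\eps|
\end{equation}
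for every integral weight $\eps$ such that each integral root has the same sign on $\nu$ and on $\nu-\eps$. If the principal series is irreducible, then \eqref{e:intro-split} holds for all $\eps$. For $E_8$ this confines $\nu$ to $256$ alcoves, whereas the fundamental parallelepiped contains $696{,}729{,}600$.

The inequality comes from comparing real and $p$-adic groups. Barchini and Trapa \cite{BT1,BT2} match part of the composition series of a real principal series with that of a $p$-adic one, as a step toward relating the two unitary duals. In the cases where such matchings have been made functorial, translation functors on the real side correspond to Jacquet functors and derivatives on the $p$-adic side \cite{CW,DHXZ}. Now unitarity strongly restricts the exponents of Jacquet modules and derivatives; for $\mathrm{GL}(n)$ this is the heart of Bernstein's criterion \cite{B}. In a graded Hecke algebra the reason is visible. A real element of the Cartan subspace is the sum of a self-adjoint element of the group algebra of $W$ and a skew-adjoint element \cite{BCT}, so the real parts of its eigenvalues on a unitary module are controlled by $W$-types. We find the same decomposition in the Casimir operator on $X\otimes E^*$. One consequence bears directly on the comparison. Real principal series reduce along infinitely many hyperplanes that have no $p$-adic counterpart, and by \eqref{e:intro-split} an irreducible unitary one never lies beyond any of them (Example \ref{e:walls}). We do not prove an equivalence of real and $p$-adic unitary duals. Nor do we prove a converse to Theorem \ref{t:main}; see Remark \ref{r:converse}.

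The closest older relative of \eqref{e:intro-main} is Parthasarathy's Dirac inequality \cite{P}, which uses the spin module where we use $E$. The deduction of unitarity from the irreducibility of a family of generalized Verma modules is due to Vogan and Wallach \cite{V2,W1}, and proving such irreducibility by translation is a familiar device. What is new in Section \ref{s:ind} is that unitarity of $Z$ supplies the required estimate. Wong \cite{Wo} proved the FPP conjecture for $\mathrm{U}(p,q)$ with explicit $K$-types; see also Miller's recent paper \cite{M}. For irreducible spherical principal series of split groups the unitary parameters are known exactly; see \cite{C} and the references there.

\section{bounds for casimir eigenvalues}
\label{s:casimir}

Let $G$ be a connected real reductive group in Harish-Chandra's class. It need not be linear. Fix a Cartan involution $\theta$ with fixed group $K$, and write $\frg_0=\frk_0\oplus\frp_0$. We drop the subscript $0$ for complexifications. Fix an invariant, $\theta$-invariant form $\ip{\,}{\,}$ which is negative definite on $\frk_0$ and positive definite on $\frp_0$. Let $\frt_0$ be a Cartan subalgebra of $\frk_0$, and let $\frh_0=\frt_0\oplus\fra_0$ be its centralizer. Let $W$ be the Weyl group of $\frh$ in $\frg$.

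A weight is \emph{real} if it lies in $\frh^*_\R=i\frt_0^*\oplus\fra_0^*$, where the form is positive definite. For $\gamma\in\frh^*$, put $\bar\gamma=(\gamma+\theta\gamma)/2$, and identify $\bar\gamma$ with the restriction of $\gamma$ to $\frt$. Write $\gamma=\gamma_z+\gamma_s$ for the decomposition into a central part and a part in the span of the roots. If $X$ has infinitesimal character $\Lam$, the Casimir operator of $\frg$ acts on $X$ by $\ip{\Lam}{\Lam}-|\rho|^2$. We set
\[
\kappa(X)=\Re\ip{\Lam}{\Lam},
\]
which is $|\Lam|^2$ when $\Lam$ is real.

No root vanishes on $\frt$. Hence every element of $i\frt_0^*$ is dominant for some $\theta$-stable system of positive roots. If $w\in W$ carries one $\theta$-stable positive system to another, then so does $\theta w\theta^{-1}$, and therefore $w$ commutes with $\theta$.

Throughout, $E$ denotes an irreducible finite-dimensional representation of $G$ with real weights. We replace $G$ by a finite cover without comment when this is needed for $E$ to exist. Let $\xi$ be the highest weight of $E$ for a $\theta$-stable positive system. By the previous paragraph, the numbers $|\xi|$, $|\bar\xi|$ and $\ip{\rho}{\xi}$ do not depend on that system.

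\begin{defn}
\label{d:lambda}
Fix positive roots of $\frt$ in $\frk$, with half sum $\rho_c$, and identify $K$-types with their highest weights. For a $K$-type $\sigma$, choose a $\theta$-stable positive system $\Delta^+_\sigma$ making $\sigma+2\rho_c$ dominant. Let $\rho_\sigma$ be its half sum, and let $\xi_\sigma$ be the $\Delta_\sigma^+$-highest weight of $E$. Let $\lam(\sigma)\in i\frt_0^*$ be the weight attached to $\sigma$ by Vogan. By \cite[Proposition 2.3]{SV}, it is dominant for $\Delta_\sigma^+$ and
\begin{equation}
\label{e:lambda}
\lam(\sigma)=\sigma+2\rho_c-\rho_\sigma+\sum_i c_i\beta_i,\qquad c_i\ge0,
\end{equation}
for certain positive imaginary roots $\beta_i$. In particular,
\begin{equation}
\label{e:lambda2}
\ip{\sigma+2\rho_c-\rho_\sigma}{\xi_\sigma}\le\ip{\lam(\sigma)}{\xi_\sigma}.
\end{equation}
\end{defn}

\begin{lemma}
\label{l:weights}
Every weight $\gamma$ of $\frt$ in $E$ satisfies
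\[
\ip{\sigma+2\rho_c}{\gamma}\le\ip{\sigma+2\rho_c}{\xi_\sigma},\qquad |\gamma|\le|\bar\xi|,\qquad |\gamma_s|\le|\bar\xi_s|.
\]
\end{lemma}

\begin{proof}
Write $\gamma=\bar\eps$, with $\eps$ a weight of $\frh$ in $E$. The first inequality holds because $\xi_\sigma-\eps$ is a sum of roots in $\Delta_\sigma^+$. For the second, take $\xi$ to be the highest weight for a $\theta$-stable positive system making $\gamma$ dominant. Then $|\gamma|^2=\ip{\gamma}{\eps}\le\ip{\gamma}{\xi}=\ip{\gamma}{\bar\xi}\le|\gamma||\bar\xi|$. The third follows from the second, since $\gamma_z=\bar\xi_z$.
\end{proof}

Choose bases $\{A_i\}$ of $\frk_0$ and $\{B_j\}$ of $\frp_0$ which are orthonormal for $-\ip{\,}{\,}$ and $\ip{\,}{\,}$ respectively. For a $(\frg,K)$-module $X$, define operators on $X\otimes E^*$ by
\[
\Omega_\frk=-\sum_i A_i\otimes A_i,\qquad \Omega_\frp=\sum_j B_j\otimes B_j,\qquad \Omega=\Omega_\frk+\Omega_\frp .
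\]
All three commute with $K$. The operator $2\Omega$ is the Casimir operator of the tensor product minus those of the two factors. The same is true of $2\Omega_\frk$, with $\frk$ in place of $\frg$.

\begin{prop}
\label{p:omegak}
On the $\sigma$-isotypic subspace of $X\otimes E^*$, the operator $\Omega_\frk$ is diagonalizable, and its eigenvalues are real numbers greater than or equal to\[
-\ip{\sigma+2\rho_c}{\xi_\sigma}-|\bar\xi|^2 .
\]
\end{prop}

\begin{proof}
Put $C(\mu)=\ip{\mu}{\mu+2\rho_c}$. Let $\tau$ be a $K$-type of $X$ and $\gamma$ a $K$-type of $E$. On the $\sigma$-isotypic part of $\tau\otimes\gamma^*$, the operator $\Omega_\frk$ is the scalar $\frac12\bigl(C(\sigma)-C(\tau)-C(\gamma)\bigr)$. If this part is nonzero, then $\tau$ occurs in $\sigma\otimes\gamma$, so
\[
C(\tau)\le C(\sigma+\gamma)=C(\sigma)+C(\gamma)+2\ip{\sigma}{\gamma}.
\]
The scalar is therefore at least $-C(\gamma)-\ip{\sigma}{\gamma}=-\ip{\sigma+2\rho_c}{\gamma}-|\gamma|^2$. Now apply Lemma \ref{l:weights}.
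\end{proof}

\begin{theorem}
\label{t:ineq}
Let $X$ be an irreducible $(\frg,K)$-module with an invariant Hermitian form. Let $V$ be a composition factor of $X\otimes E^*$, and let $\sigma$ be a $K$-type of $V$. Suppose that the form is definite on the sum of the isotypic subspaces of $X$ for the $K$-types occurring in $\sigma\otimes E$. (This is automatic if $X$ is unitary.) Then
\begin{equation}
\label{e:ineq}
\kappa(X)-\kappa(V)\;\le\;2\ip{\sigma+2\rho_c-\rho_\sigma}{\xi_\sigma}+2|\bar\xi|^2-|\xi|^2 .
\end{equation}
In particular, \eqref{e:intro-main} holds.
\end{theorem}

\begin{proof}
We may assume the form is positive on the subspace in question. Since $E$ has real weights, $E^*$ has an inner product for which $\frk_0$ acts by skew-adjoint operators and $\frp_0$ by self-adjoint operators. On $X$, both $\frk_0$ and $\frp_0$ act by skew-adjoint operators. Give $X\otimes E^*$ the product form $(\,,\,)$. Then $\Omega_\frk$ is self-adjoint and $\Omega_\frp$ is skew-adjoint.

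Let $Y$ be the $\sigma$-isotypic subspace of $X\otimes E^*$. It is finite-dimensional and stable under $\Omega_\frk$ and $\Omega_\frp$. Only the $K$-types of $X$ occurring in $\sigma\otimes E$ contribute to $Y$, so the form is positive definite on $Y$. On the subquotient $V$, the operator $\Omega$ acts by the scalar $e$ given by
\[
2e=\ip{\Lam_V}{\Lam_V}-\ip{\Lam_X}{\Lam_X}-|\xi|^2-2\ip{\rho}{\xi}.
\]
Because $\sigma$ occurs in $V$, there is an eigenvector $v\in Y$ of $\Omega$ with eigenvalue $e$. Since $(\Omega_\frp v,v)$ is purely imaginary, Proposition \ref{p:omegak} gives
\[
\Re(e)\,(v,v)=(\Omega_\frk v,v)\ge-\bigl(\ip{\sigma+2\rho_c}{\xi_\sigma}+|\bar\xi|^2\bigr)(v,v).
\]
This is \eqref{e:ineq}. The last assertion follows from \eqref{e:lambda2} and $|\bar\xi|\le|\xi|$.
\end{proof}

For Section \ref{s:ind} we need a version involving only a $K$-type of $X$.

\begin{cor}
\label{c:ineq}
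Let $X$ be irreducible and unitary, and let $\tau$ be a $K$-type of $X$. Then every composition factor $V$ of $X\otimes E^*$ satisfies
\[
\kappa(X)-\kappa(V)\le 2\ip{\lam(\tau)}{\xi_\tau}+4|\xi_s|^2-|\xi|^2 .
\]
\end{cor}

\begin{proof}
The module $X\otimes E^*$ has finite length, and each generalized eigenspace of the Casimir operator is a direct summand. So without changing $\kappa(V)$ we may assume that $V$ is a quotient of $X\otimes E^*$. Then $X$ embeds in $V\otimes E$. Hence $V$ has a $K$-type $\sigma$ occurring in $\tau\otimes E^*$, and $\sigma=\tau-\gamma$ for some weight $\gamma$ of $\frt$ in $E$. By Lemma \ref{l:weights},
\[
\ip{\tau+2\rho_c}{\xi_\sigma}\le\ip{\tau+2\rho_c}{\xi_\tau}
\qquad\text{and}\qquad
\ip{\gamma}{\xi_\sigma}\ge|\bar\xi_z|^2-|\bar\xi_s|^2 .
\]
Substitute these into \eqref{e:ineq}, and use $|\bar\xi|^2=|\bar\xi_z|^2+|\bar\xi_s|^2$. This gives
\[
\kappa(X)-\kappa(V)\le2\ip{\tau+2\rho_c-\rho_\tau}{\xi_\tau}+4|\bar\xi_s|^2-|\xi|^2,
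\]
and \eqref{e:lambda2} completes the proof.
\end{proof}

\begin{example}
\label{e:sl2}
Let $G=\mathrm{SL}(2,\R)$ and $E=\C^2$. Identify weights with numbers so that $\rho=\xi=1$. Let $X$ be an irreducible unitary principal series with real parameter $\nu\ge0$, and let $V$ be a factor of the principal series of the opposite parity with parameter $\nu-1$. If $X$ is spherical, we can take $\sigma=1$, and \eqref{e:ineq} reads $2\nu-1\le1$. If $X$ is not spherical, we can take $\sigma=0$, and \eqref{e:ineq} reads $2\nu-1\le-1$. These are the exact bounds for the complementary series. If $X$ is a discrete series with lowest $K$-type $n+1\geq 2$, take $V$ to be the discrete series or limit with lowest $K$-type $\sigma=n$. Then both sides of \eqref{e:ineq} equal $2n-1$.
\end{example}

\section{bounds for unitary parameters}
\label{s:parameters}

In this section infinitesimal characters are real, and we apply Theorem \ref{t:ineq} to translation functors. The results are Theorems \ref{t:fpp} and \ref{t:split}.

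\subsection{Preliminaries.}
For real weights $\gamma$ and $\eps$, write $\mip{\gamma}{\eps}=\max_{w\in W}\ip{w\gamma}{\eps}$. Suppose, in Theorem \ref{t:ineq}, that $\Lam_X=\Lam$ and $\Lam_V=\Lam-\eps$, where $\eps$ is an extremal weight of $E$. Then \eqref{e:ineq} and \eqref{e:lambda2} give
\begin{equation}
\label{e:extremal}
\ip{\Lam-\eps}{\eps}\le\mip{\lam(\sigma)}{\eps}+|\bar\xi|^2-|\xi|^2 .
\end{equation}

We say that $\Lam$ and $\Lam-\eps$ lie in the \emph{same integral facet} if $\ip{\Lam}{\beta^\vee}$ and $\ip{\Lam-\eps}{\beta^\vee}$ have the same sign (positive, zero or negative) for every root $\beta$ with $\ip{\Lam}{\beta^\vee}\in\Z$. In that case, let $\psi(X)$ be the summand of $X\otimes E^*$ with generalized infinitesimal character $\Lam-\eps$. The translation principle \cite[Chapter VII]{KV} says that $\psi$ is an equivalence between the categories of modules with the two generalized infinitesimal characters. It takes a principal series, or a module cohomologically induced in the good range, to the one whose inducing data are translated by $-\eps$.

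We write $\caL_S$ for cohomological induction from a $\theta$-stable parabolic subalgebra $\frq=\frl\oplus\fru$ in the degree $S=\dim(\fru\cap\frk)$, normalized as in \cite{KV}. It adds $\rho(\fru)$ to infinitesimal characters. A module $Z$ is in the \emph{good range} if $\Re\ip{\Lam_Z+\rho(\fru)}{\beta}>0$ for all roots $\beta$ of $\fru$. In that range cohomological induction is exact, is concentrated in degree $S$, and takes irreducible modules to irreducible modules \cite[Theorem 0.50]{KV}.

Finally, we recall part of Vogan's classification \cite[Theorem 2.9 and Proposition 4.1]{SV}. Let $V$ be irreducible with lowest $K$-type $\sigma$, and put $\lam=\lam(\sigma)$. Let $\frq(\lam)=\frg(\lam)\oplus\fru(\lam)$ be the $\theta$-stable parabolic subalgebra defined by $\lam$. Then $V$ is a composition factor of a module cohomologically induced from $\frq(\lam)$. The inducing module has infinitesimal character $\Lam_1-\rho(\fru(\lam))$, where $\Lam_1$ is a weight of a $\theta$-stable Cartan subalgebra $\frh_1\subset\frg(\lam)$ with
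\begin{equation}
\label{e:vogan}
\lam=\tfrac12(\Lam_1+\theta\Lam_1).
\end{equation}

\subsection{Dominant translations.}
Fix a $\theta$-stable positive system. Let $X$ be an irreducible module with a nonzero invariant Hermitian form and real dominant infinitesimal character $\Lam$. The Hermitian dual of $X$ has infinitesimal character $\theta\Lam$, which is again dominant, so $\theta\Lam=\Lam$.

Suppose that $\ip{\Lam}{\alpha^\vee}>1$ for a simple root $\alpha$. Let $\xi$ be the sum of the fundamental weights for the one or two roots in the set $\{\alpha,\theta\alpha\}$, and let $E$ have highest weight $\xi$. Then $\theta\xi=\xi$, and $\Lam'=\Lam-\xi$ is dominant with the same stabilizer in $W$ as $\Lam$. So $V=\psi(X)$ is irreducible. Let $\sigma$ be a lowest $K$-type of $V$.

\begin{theorem}
\label{t:fpp}
In this setting, at least one of the following holds.
\begin{enumerate}
\item[(a)] The form on $X$ is indefinite on the $K$-types occurring in $\sigma\otimes E$.
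\item[(b)] There is a $\theta$-stable parabolic subalgebra, defined by a conjugate of $\xi$, such that $X\simeq\caL_S(Z)$ with $Z$ irreducible and in the good range.
\end{enumerate}
In particular, if $X$ is unitary and is not cohomologically induced in the good range from a proper parabolic subalgebra, then $\ip{\Lam}{\alpha^\vee}\le1$ for all simple roots $\alpha$.
\end{theorem}

\begin{proof}
Suppose (a) fails. Then \eqref{e:extremal} applies, and gives $\ip{\Lam'}{\xi}\le\mip{\lam}{\xi}$, where $\lam=\lam(\sigma)$. Take $\frh_1$ and $\Lam_1$ as in \eqref{e:vogan}; then $\Lam_1$ is conjugate to $\Lam'$. Let $\Xi$ be the set of extremal weights of $\frh_1$ in $E$. It is $\theta$-stable, because $\theta\xi=\xi$. Choose $\xi_1\in\Xi$ with $\ip{\lam}{\xi_1}=\mip{\lam}{\xi}$. Then
\[
\ip{\Lam'}{\xi}\le\ip{\lam}{\xi_1}=\tfrac12\bigl(\ip{\Lam_1}{\xi_1}+\ip{\Lam_1}{\theta\xi_1}\bigr).
\]
The maximum of $\ip{\Lam_1}{\cdot\,}$ on $\Xi$ is $\ip{\Lam'}{\xi}$. It is attained at only one point, since the stabilizer of $\Lam'$ fixes $\xi$. Hence $\theta\xi_1=\xi_1$, and the pair $(\Lam_1,\xi_1)$ is conjugate to $(\Lam',\xi)$.

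Let $\frq=\frl\oplus\fru$ be the $\theta$-stable parabolic subalgebra defined by $\xi_1$. The weight $\Lam_1$ is strictly positive on the roots of $\fru$. The same is then true of $\theta\Lam_1$, and so of $\lam$. Thus $\frq(\lam)\subset\frq$. By induction in stages \cite[Chapter XI]{KV}, $V$ is a composition factor of a module induced from $\frq$, where the inducing module has infinitesimal character $\Lam_1-\rho(\fru)$. This is in the good range, so $V\simeq\caL_S(Z')$ with $Z'$ irreducible. The module $Z=Z'\otimes\C_{\xi_1}$ is also in the good range, and $\psi(\caL_S(Z))\simeq V$. Since $\psi$ is an equivalence, $X\simeq\caL_S(Z)$.
\end{proof}

The last sentence of Theorem \ref{t:fpp} is the FPP theorem of \cite{DM}; what is added here is the explicit set of $K$-types in (a).

\subsection{General translations.}
The proof of \eqref{e:extremal} does not require $\eps$ to be dominant, or $\Lam-\eps$ to lie in the chamber of $\Lam$. We spell out the consequence for split groups, where it takes its simplest form.

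Let $G$ be the split real form of a simply connected complex semisimple group, with minimal parabolic subgroup $MAN$. We identify the weights of $A$ with $\frh_\R^*$ by an inner automorphism of $\frg$. For a character $\delta$ of $M$ and a real weight $\nu$, let $I(\delta,\nu)$ be the normalized principal series. Its lowest $K$-types are the \emph{fine} ones, and they satisfy $\lam(\sigma)=0$. If $\nu$ is dominant, every irreducible quotient of $I(\delta,\nu)$ contains a fine $K$-type \cite[Chapters 4 and 6]{V1}.

\begin{theorem}
\label{t:split}
Let $\nu$ be real and dominant, and let $X$ be an irreducible unitary quotient of $I(\delta,\nu)$. Let $\eps$ be an integral weight, and let $E$ have extremal weight $\eps$. Assume either that
\begin{enumerate}
\item[(a)] $\nu$ and $\nu-\eps$ lie in the same integral facet, or that
\item[(b)] $X=I(\delta,\nu)$.
\end{enumerate}
Then
\[
\ip{\nu}{\eps}\le|\bar\xi|^2\le|\eps|^2 .
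\]
In particular $|\nu|\le|\nu-2\eps|$, as in \eqref{e:intro-split}.
\end{theorem}

\begin{proof}
By \eqref{e:extremal}, it is enough to find a composition factor $V$ of $X\otimes E^*$ which has infinitesimal character $\nu-\eps$ and contains a fine $K$-type. The module $I(\delta,\nu)\otimes E^*$ is filtered by principal series, one for each weight of $E$ counted with multiplicity. Among them is $I(\delta',\nu-\eps)$, for a suitable $\delta'$. This settles case (b).

In case (a), $V=\psi(X)$ is an irreducible quotient of $I(\delta',\nu-\eps)$. Move $\nu-\eps$ into the dominant chamber by a shortest sequence of simple reflections. Each wall that is crossed belongs to a positive root $\beta$ with $\ip{\nu-\eps}{\beta^\vee}<0$. By (a), such a root is not integral. Principal series of $\mathrm{SL}(2,\R)$ with nonintegral parameter are irreducible, so the intertwining operator for each of these reflections is an isomorphism. Hence $V$ is a quotient of a principal series with dominant parameter, and it contains a fine $K$-type.
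\end{proof}

Condition (a) holds whenever $\eps$ is orthogonal to all the roots that are integral on $\nu$. So the theorem also bounds complementary series that are induced from small representations of a Levi subgroup.

\begin{example}
\label{e:sln}
Let $G=\mathrm{SL}(n,\R)$, and let $E$ be $\C^n$ or its dual. In the usual coordinates $\bar\xi=\frac12(e_1-e_n)$, so $|\bar\xi|^2=\frac12$. Case (b) gives $|\nu_i|\le\frac12$ for all $i$. This is the best possible closed bound.
\end{example}

\begin{example}
\label{e:walls}
In case (b), take $\eps$ to be a root $\beta$. We find that
\[
|\ip{\nu}{\beta^\vee}|\le2\qquad\text{for all roots $\beta$,}
\]
for every $\delta$. If $G$ is simple of rank $r$, then $\nu$ lies in twice the fundamental alcove, which consists of $2^r$ alcoves. The fundamental parallelepiped consists of $|W|/f$ alcoves, where $f$ is the index of connection.

The unitarity algorithm of \cite{ALTV} deforms $\nu$ to zero along the segment $t\nu$. A principal series of $G$ can reduce only where some $\ip{\nu}{\beta^\vee}$ is an integer. So for $0<t<1$ the segment crosses no hyperplanes of reducibility except those of the form $\ip{\nu}{\beta^\vee}=1$. These are the hyperplanes along which the principal series of the split $p$-adic group reduce.
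\end{example}

\section{unitarity of induced modules}
\label{s:ind}

We return to the general setting of Section \ref{s:casimir}, with arbitrary infinitesimal characters. The goal is Theorem \ref{t:main}.

\subsection{Preliminaries.}
Let $\frq=\frl\oplus\fru$ be the $\theta$-stable parabolic subalgebra defined by an element of $i\frt_0^*$, and let $\frq^-=\frl\oplus\fru^-$ be its opposite. The Levi subgroup $L$ is connected and in Harish-Chandra's class, so Section \ref{s:casimir} applies to it. We write $\lam^L$ for the map of Definition \ref{d:lambda} for $L$. From now on, the subscripts $z$ and $s$ refer to $\frl$.

Extend a $\theta$-stable positive system for $\frl$ by the roots of $\fru$. Let $\xi$ be the sum of the fundamental weights for the simple roots that lie in $\fru$. Then $\xi$ belongs to $i\frt_0^*$, is orthogonal to the roots of $\frl$, and is positive on the roots of $\fru$. Let $E$ have highest weight $\xi$. We decompose it into irreducible $L$-modules,
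\[
E=\C_\xi\oplus F_1\oplus\cdots\oplus F_m .
\]

Let $Z$ be an irreducible unitary $(\frl,L\cap K)$-module. For $t\in\R$, define
\[
Z_t=Z\otimes\C_{\rho(\fru)+t\xi},\qquad
\caM_t=U(\frg)\otimes_{U(\frq^-)}\bigl(Z_t\otimes\C_{\rho(\fru)}\bigr).
\]
Both have infinitesimal character $\Lam+t\xi$, where $\Lam=\Lam_Z+\rho(\fru)$. The cohomologically induced modules $\caL_j(Z)$ are the derived Bernstein functors applied to $\caM_0$. We use the following criterion, on which the proofs of the unitarizability theorem by Vogan and Wallach are based. See \cite[Theorem 7.1]{V2}, \cite{W1} and \cite[\S6.7]{W2}.

\begin{prop}
\label{p:vw}
Suppose that $\caM_t$ is irreducible for every real $t\ge0$. Then $\caL_j(Z)=0$ for $j\ne S$, and $\caL_S(Z)$ is unitary or zero.
\end{prop}

\subsection{Irreducibility.}
We grade $\frl$-modules by the eigenvalues of the central element of $\frl$ dual to $\xi$. The lowest degree part of $\caM_t$ is $Z_t\otimes\C_{\rho(\fru)}$. Since $Z$ is irreducible, $\caM_t$ is reducible if and only if it has a nonzero homogeneous $\frl$-submodule $R$, in some higher degree, which is annihilated by $\fru^-$. Computing the Casimir operator of $\frg$ on such an $R$, we find that
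\begin{equation}
\label{e:singular}
\kappa(V)=\kappa(Z_t)\quad\text{for every composition factor $V$ of $R\otimes\C_{-\rho(\fru)}$.}
\end{equation}

\begin{lemma}
\label{l:descent}
\begin{enumerate}
\item[(a)] For $t$ sufficiently large, $\caM_t$ is irreducible.
\item[(b)] Suppose that $\caM_t$ is irreducible, and that $\kappa(V)\ne\kappa(Z_{t-1})$ for every composition factor $V$ of every $Z_t\otimes F_i^*$. Then $\caM_{t-1}$ is irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As an $\frl$-module, $\caM_t\otimes\C_{-\rho(\fru)}\simeq U(\fru)\otimes Z_t$. So a factor $V$ as in \eqref{e:singular} has infinitesimal character $\Lam+t\xi+\eta$, with $\eta$ a nonempty sum of roots of $\fru$. Then $\kappa(V)-\kappa(Z_t)=2\Re\ip{\Lam+t\xi}{\eta}+|\eta|^2$. This is positive once $\Re\ip{\Lam+t\xi}{\beta}>0$ for all roots $\beta$ of $\fru$, contradicting \eqref{e:singular}.

(b) The lowest weight line $\C_{-\xi}$ of $E^*$ is a $\frq^-$-submodule. By the tensor identity, $\caM_{t-1}$ is therefore a submodule of $\caM_t\otimes E^*$. Projecting $\caM_t$ onto its lowest degree gives an $\frl$-map
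\[
\pi:(\caM_t\otimes E^*)^{\fru^-}\longrightarrow Z_t\otimes\C_{\rho(\fru)}\otimes E^* .
\]
We claim that $\pi$ is injective. Let $v$ be a nonzero $\fru^-$-invariant vector, and let $v'$ be its nonzero component of highest degree in the factor $E^*$. Since $\fru^-$ lowers degrees in $E^*$, we have $v'\in\caM_t^{\fru^-}\otimes E^*$. Because $\caM_t$ is irreducible, $\caM_t^{\fru^-}$ is its lowest degree part. Hence $\pi(v)\neq0$.

Now suppose $\caM_{t-1}$ is reducible, and choose $R\subset\caM_{t-1}$ as above. Its degree is higher than that of $Z_{t-1}\otimes\C_{\rho(\fru)}$. So $\pi$ embeds $R\otimes\C_{-\rho(\fru)}$ in $\bigoplus_i Z_t\otimes F_i^*$. By \eqref{e:singular}, applied at $t-1$, this contradicts the hypothesis.
\end{proof}

It remains to separate the Casimir eigenvalues. This is where the unitarity of $Z$ enters.

\begin{prop}
\label{p:separate}
Suppose that $Z$ has an $L\cap K$-type $\tau$ satisfying \eqref{e:intro-ind}. Then for all $t\ge1$, every composition factor $V$ of every $Z_t\otimes F_i^*$ satisfies $\kappa(V)>\kappa(Z_{t-1})$.
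\end{prop}

\begin{proof}
Use the positive system for $\frl$ attached to $\tau$ in Definition \ref{d:lambda}, extended by the roots of $\fru$. Put $\lam=\lam^L(\tau)+\rho(\fru)$. The hypothesis implies that
\begin{equation}
\label{e:dominant}
\lam-3\xi\ \text{ is dominant for $\frg$.}
\end{equation}
Write the highest weight of $F_i$ as $\eps=\xi-\eta$. Then $\eta$ is a nonempty sum of positive roots, and $\eps_s=-\eta_s$. From $|\eps|\le|\xi|$ we obtain
\begin{equation}
\label{e:eta}
2\ip{\xi}{\eta}\ge|\eta|^2>0 .
\end{equation}
In particular $\eta_z\ne0$.

Apply Corollary \ref{c:ineq} to the group $L$ and the module $Z\otimes F_i^*$. Then twist by the central weight $\zeta=\rho(\fru)+t\xi$, which adds $2\ip{\zeta}{\eps}$ to the left side of the inequality. The result is
\begin{equation}
\label{e:first}
\kappa(Z_t)-\kappa(V)\le2\ip{\lam+t\xi}{\eps}+4|\eta_s|^2-|\eps|^2 .
\end{equation}
The weights $\Lam_Z$, $\tau$ and $\lam^L(\tau)$ agree on the center of $\frl$ intersected with $\frk$. Hence $\ip{\Lam}{\xi}=\ip{\lam}{\xi}$, and
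\begin{equation}
\label{e:second}
\kappa(Z_t)-\kappa(Z_{t-1})=2\ip{\lam+t\xi}{\xi}-|\xi|^2 .
\end{equation}
Subtract \eqref{e:first} from \eqref{e:second}, and use $|\eps|^2-|\xi|^2=|\eta|^2-2\ip{\xi}{\eta}$:
\begin{equation}
\label{e:third}
\kappa(V)-\kappa(Z_{t-1})\ge2\ip{\lam}{\eta}+2(t-1)\ip{\xi}{\eta}+|\eta|^2-4|\eta_s|^2 .
\end{equation}
By \eqref{e:dominant} and \eqref{e:eta}, $2\ip{\lam}{\eta}\ge6\ip{\xi}{\eta}\ge3|\eta|^2$. So the right side of \eqref{e:third} is at least $4|\eta|^2-4|\eta_s|^2=4|\eta_z|^2$, which is positive.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{t:main}
Let $G$ be a connected real reductive group in Harish-Chandra's class, let $\frq=\frl\oplus\fru$ be a $\theta$-stable parabolic subalgebra, and let $Z$ be an irreducible unitary $(\frl,L\cap K)$-module. Suppose that some $L\cap K$-type $\tau$ of $Z$ satisfies
\[
\ip{\lam^L(\tau)+\rho(\fru)}{\beta^\vee}\ge3\qquad\text{for all roots $\beta$ of $\fru$.}
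\]
Then $\caL_j(Z)=0$ for $j\ne S$, and $\caL_S(Z)$ is unitary and contains the $K$-type with highest weight $\tau+2\rho(\fru\cap\frp)$.
\end{theorem}

\begin{proof}
Fix $t\ge0$. By Lemma \ref{l:descent}(a), $\caM_{t+n}$ is irreducible for a large integer $n$. Lemma \ref{l:descent}(b) and Proposition \ref{p:separate}, applied $n$ times, show that $\caM_t$ is irreducible. Proposition \ref{p:vw} now gives the vanishing and the unitarity.

Take the positive roots of $\frk$ to be those of $\frl\cap\frk$ together with those of $\fru\cap\frk$. Put $\mu=\tau+2\rho(\fru\cap\frp)$. By the bottom layer map \cite[Lemma 2.7 and Proposition 2.8]{SV}, it suffices to show that $\mu$ is dominant for $K$. It is dominant for $L\cap K$. By \eqref{e:lambda} for $L$, in the notation of the previous proof,
\[
\mu+2\rho_c=\lam+\rho-\sum_i c_i\beta_i ,
\]
where $c_i\ge0$ and the $\beta_i$ are positive roots of $\frl$. This weight is dominant for $\frl$, and it pairs to at least $4$ with the coroot of each simple root in $\fru$. It therefore pairs to at least $4$ with the coroot of every root of $\fru$. Since $|\bar\beta|\le|\beta|$, the same holds for the coroots of the roots of $\frt$ in $\fru\cap\frk$. As $2\rho_c$ pairs to $2$ with each simple coroot of $\frk$, the weight $\mu$ is dominant.
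\end{proof}

\begin{example}
\label{e:sp}
Let $G=\mathrm{Sp}(4n,\R)$, of rank $2n$, and let $L=\mathrm{U}(n,n)$. Choose coordinates so that the roots of $\fru$ are $e_i+e_j$ with $i\le j$. Let $Z=Z^0\otimes\det^m$, where $Z^0$ is any irreducible spherical unitary representation of $L$. Since $L$ is quasisplit, the $L\cap K$-type $\tau=\det^m$ has
\[
\lam^L(\tau)+\rho(\fru)=(\gamma,\dots,\gamma),\qquad\gamma=m+n+\tfrac12 .
\]
Theorem \ref{t:main} shows that $\caL_S(Z)$ is unitary for every $Z^0$ as soon as $\gamma\ge3$. To put every $Z^0$ in the weakly good range, one needs $\gamma\ge n-\frac12$.
\end{example}

\begin{example}
\label{e:upq}
For particular groups the constant can be lowered. Let $G=\mathrm{U}(p,q)$, with $n=p+q$, and let $\frl\simeq\mathfrak{gl}(k)\oplus\mathfrak{gl}(n-k)$. We may use $E=\bigwedge^k\C^n$, with
\[
F_j=\textstyle\bigwedge^{k-j}\C^k\otimes\bigwedge^j\C^{n-k}\qquad(j\ge1).
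\]
Any two weights of $F_j$ have inner product at least $k-2j$. Using this estimate for $\ip{\gamma}{\xi_\sigma}$ in the proof of Corollary \ref{c:ineq}, we may replace $4|\eta_s|^2$ by $4j$ in \eqref{e:third}. Here $\eta$ is a sum of $j$ orthogonal roots of $\fru$, so $|\eta|^2=2j$. Thus the vanishing and unitarity assertions of Theorem \ref{t:main} hold as soon as $\ip{\lam^L(\tau)+\rho(\fru)}{\beta^\vee}>1$ for all roots $\beta$ of $\fru$.
\end{example}

\begin{remark}
\label{r:converse}
We do not know the best constant in Theorem \ref{t:main}. We also do not know whether, for some absolute constant, the unitarity of $\caL_S(Z)$ forces that of a Hermitian module $Z$. In the good range it does \cite{V2}. Outside that range one would have to show that the non-unitarity of $Z$ is always visible on $L\cap K$-types in the bottom layer. Theorem \ref{t:ineq} shows this only for the non-unitarity that \eqref{e:ineq} detects, and only when the $L\cap K$-types of $\sigma\otimes E$ lie in that layer.
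\end{remark}

\end{document}
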